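\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\numberwithin{subsubsection}{section}
\theoremstyle{plain}
\swapnumbers
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\AOp}{\mathsf{A}}
\newcommand{\BOp}{\mathsf{B}}
\newcommand{\COp}{\mathsf{C}}
\newcommand{\DOp}{\mathsf{D}}
\newcommand{\JOp}{\mathsf{J}}
\newcommand{\KOp}{\mathsf{K}}
\newcommand{\MOp}{\mathsf{M}}
\newcommand{\POp}{\mathsf{P}}
\newcommand{\QOp}{\mathsf{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\RO}{\mathtt{R}\Omega^*_{\sharp}}
\DeclareMathOperator{\Map}{\mathtt{Map}}
\DeclareMathOperator{\Aut}{\mathtt{Aut}}
\DeclareMathOperator{\GT}{\mathit{GT}}
\DeclareMathOperator{\SO}{\mathtt{SO}}
\DeclareMathOperator{\CH}{\mathtt{CH}}
\DeclareMathOperator{\EM}{\mathtt{EM}}
\DeclareMathOperator{\MC}{\mathtt{MC}}
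\DeclareMathOperator{\Tot}{\mathtt{Tot}}
\DeclareMathOperator{\In}{\mathit{In}}

\title{The homotopy automorphisms of the operad of stable curves of genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of homotopy automorphisms of the rationalization of the Deligne--Mumford--Knudsen operad $\overline{\mathcal{M}}_{0,r+1}$ is weakly equivalent to the discrete Grothendieck--Teichm\"uller group $\GT(\QQ)$. In particular, this group acts faithfully on an operad of simply connected projective manifolds, and the rational formality quasi-isomorphisms of this operad correspond bijectively to Drinfeld's associators. The proof relies on a small Hopf cooperad model with a non-trivial term of arity one, in the sense of Fresse's extended rational homotopy theory of operads.
\end{abstract}

\maketitle

\section*{Introduction}

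Fresse proved in~\cite{FresseBook} that Drinfeld's Grothendieck--Teichm\"uller group $\GT(\QQ)$ is the group of homotopy classes of homotopy automorphisms of the rationalization of the little $2$-discs operad $\DOp$. Horel obtained a profinite counterpart of this theorem~\cite{Horel}, which Boavida de Brito, Horel and Robertson extended to the operad of surfaces of genus zero~\cite{BHR}. These operads consist of aspherical spaces, and the Grothendieck--Teichm\"uller group acts through their fundamental groups. Our goal is to compute the homotopy automorphisms of a related operad whose spaces are simply connected. This is the operad $\MOp$ formed by the moduli spaces $\MOp(r)=\overline{\mathcal{M}}_{0,r+1}$ of stable complex curves of genus zero, with $\MOp(1)=*$, whose composition products glue curves at marked points.

Drummond-Cole proved, after a suggestion of Kontsevich, that $\MOp$ is obtained from the framed little discs operad $\DOp^{fr}$ by killing the circle of unary operations~\cite{DrummondCole}. It is deduced from this result in~\cite{BHR} that the profinite Grothendieck--Teichm\"uller group acts non-trivially on the profinite completion of $\MOp$. The non-triviality is already visible on the group $H_2(\MOp(3))$, where the action is given by the cyclotomic character. To our knowledge, two questions have remained open, in the profinite as well as in the rational setting. Is the action faithful? Does $\MOp$ have other homotopy automorphisms? We answer both questions in the rational setting. We prove in Theorem~\ref{thm:main} that there is a weak equivalence
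\begin{equation*}
\Aut^h(\MOp^{\QQ})\sim\GT(\QQ).
\end{equation*}
Thus the action is faithful, it accounts for all automorphisms, and there are no higher homotopies. The operad $\MOp$ is known to be formal (see~\cite{GNPR}), and we deduce that its formality quasi-isomorphisms are classified by Drinfeld's associators. We make no claim about the profinite problem.

The main tool is taken from Fresse's paper~\cite{FresseExtended}. The idea of that paper is to allow cooperations of arity one in the Sullivan model of an operad, provided that they are conilpotent, and to control them by an operadic James construction, in which the unary vertices labelled by the unit are erased from trees. The operad $\MOp$ has no unary operation, but we use this idea to give it a model $\KOp$ whose term of arity one is the Weil algebra of the circle. This model is a sum over trees with marked edges, of the same shape as the James construction. Its advantage over the cohomology of $\MOp$ is that it maps onto the cohomology of $\DOp^{fr}$, with a kernel spanned by the trees that have at least one marked edge.

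Our main observation is that the higher Hochschild homology of the $2$-sphere with coefficients in this kernel vanishes. The reason is that a marked edge divides the inputs of an operation into two classes, while a connected space admits no such division. Since this homology theory governs the obstructions to constructing operad morphisms with source $\DOp$, we conclude that the spaces of maps from $\DOp$ to $\DOp^{\QQ}$ and to $\MOp^{\QQ}$ only differ by a rational circle. The theorem then follows from the results of Fresse and Drummond-Cole.

Algebraic forms of Drummond-Cole's theorem, which do not involve the cup product, were obtained in~\cite{DCV,KMS}. In each arity, our model is close to the residue complex of Getzler~\cite{Getzler} and to the Leray model of~\cite{BDF}. The use of a weight tower to study mapping spaces of operads goes back to~\cite{FresseBook,FTW}. The link with higher Hochschild homology~\cite{Pirashvili} is due to Arone and Turchin~\cite{AroneTurchin}.

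We recall the results that we need in the first section. We construct the model $\KOp$ in the second section, and we prove the vanishing statement in the third. We compare the mapping spaces in the fourth section, and we give the applications to homotopy automorphisms and to associators in the last one.

\section{The background on operads and their rational models}\label{sec:background}

\subsubsection{The extended rational homotopy theory}\label{background:models}
Our operads are symmetric, are indexed by finite sets, and have no term of arity zero unless we say otherwise. All mapping spaces are derived. The ground field is $\QQ$, and a Hopf cooperad is a conilpotent cooperad in commutative cochain dg-algebras.

We use the following results of~\cite[\S\S 1--3]{FresseExtended}. Hopf cooperads form a model category, whose weak equivalences are the quasi-isomorphisms. The derived Sullivan realization, applied in each arity, takes a Hopf cooperad $\COp$ to an operad $\langle\COp\rangle$. This functor has a derived adjoint $\RO$, so that
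\begin{equation*}
\Map(\POp,\langle\COp\rangle)\sim\Map(\COp,\RO(\POp)).
\end{equation*}
If $\POp(1)$ is connected and the spaces $\POp(r)$ have rational homology of finite type, then $\RO(\POp)(r)$ is quasi-isomorphic to the Sullivan algebra of forms on $\POp(r)$. The rationalization of $\POp$ is $\POp^{\QQ}=\langle\RO(\POp)\rangle$. We say that a morphism $\POp\to\langle\COp\rangle$ is a \emph{model} if its adjoint is a quasi-isomorphism.

Operads in simplicial sets have the same homotopy theory as operad objects in the $\infty$-category of spaces (see~\cite{Bergner} and~\cite[\S 3]{KW}). We may therefore apply to an operad object any functor that preserves weak equivalences and preserves finite products up to weak equivalence. A Hopf cooperad $\COp$ is an operad object in the opposite of the category of commutative dg-algebras, and $\langle\COp\rangle$ is obtained in this way.

\subsubsection{The little discs operads}\label{background:discs}
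Let $\Gamma$ be the category of finite pointed sets $I_+=I\amalg\{*\}$. For a functor $F$ on $\Gamma$, we write $F(I)=F(I_+)$. For a subset $P\subset I$, let $p:I_+\to(I/P)_+$ be the map that collapses $P$ to a new element, and let $s:I_+\to P_+$ be the map that sends the complement of $P$ to the base point.

The algebra $\BOp(I)=H^*(\DOp^{fr}(I))$ is generated by classes $\omega_{ij}=\omega_{ji}$ of degree $1$, for $i,j\in I$, subject to the Arnold relations
\begin{equation}\tag{R1}
\omega_{ij}\omega_{jk}+\omega_{jk}\omega_{ki}+\omega_{ki}\omega_{ij}=0.
\end{equation}
We allow $i=j$, and $\omega_{ii}$ is the class of the $i$th framing. The relation is trivial unless $i,j,k$ are distinct. A pointed map $f$ acts by $f_*\omega_{ij}=\omega_{f(i)f(j)}$, where the right-hand side is zero if one of the indices is the base point. The coproducts $\BOp(I)\to\BOp(I/P)\otimes\BOp(P)$ are given on the generators by
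\begin{equation}\tag{$*$}\label{eq:coproduct}
z\mapsto p_*z\otimes1+1\otimes s_*z.
\end{equation}
The cohomology of $\DOp$ is the quotient $\AOp=\BOp/(\omega_{ii})$. We use three known results.
\begin{enumerate}
\item A rational Drinfeld associator determines models $\DOp\to\langle\AOp\rangle$ and $\DOp^{fr}\to\langle\BOp\rangle$, which commute up to homotopy with the morphisms $\DOp\to\DOp^{fr}$ and $\langle\AOp\rangle\to\langle\BOp\rangle$. They are obtained by taking classifying spaces in Tamarkin's morphism from parenthesized braids to chord diagrams~\cite{Tamarkin} and in its extension to ribbon braids by \v{S}evera~\cite{Severa}. See~\cite[Chapter II.14]{FresseBook} for the passage to Hopf cooperads.
\item Let $\DOp_+$ be the little discs operad with one operation of arity zero. If $\QOp$ is an operad with $\QOp(0)\sim\QOp(1)\sim*$, then forgetting arity zero gives a weak equivalence $\Map(\DOp_+,\QOp)\sim\Map(\DOp,\QOp)$~\cite{HKK}.
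\item The invertible components of $\Map(\DOp,\DOp^{\QQ})\sim\Map(\RO(\DOp),\RO(\DOp))$ form the group $\GT(\QQ)$, up to the reversal of composition caused by contravariance, and each of them is a $K(\QQ,1)$. This is the main theorem of~\cite[Part III]{FresseBook}, from which we remove arity zero by using (2).
\end{enumerate}

\subsubsection{The operad of stable curves}\label{background:curves}
The spaces $\MOp(r)$ are simply connected. By Keel's theorem~\cite{Keel}, the algebra $H^*(\MOp(r))$ is generated in degree $2$, and
\begin{equation*}
\dim H^2(\MOp(r))=2^r-1-r(r+1)/2.
\end{equation*}
The theorem of Drummond-Cole~\cite{DrummondCole} states that $\MOp$ is the homotopy pushout of the diagram of operads $*\leftarrow\SO(2)\to\DOp^{fr}$, where the first two operads are concentrated in arity one. We write $q:\DOp\to\DOp^{fr}\to\MOp$ for the resulting morphism. We use this theorem in the following standard form.

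\begin{prop}\label{prop:fixed points}
If $\QOp(1)$ is contractible, then restriction gives weak equivalences
\begin{equation*}
\Map(\MOp,\QOp)\sim\Map(\DOp^{fr},\QOp)\sim\Map(\DOp,\QOp)^{h\SO(2)}.
\end{equation*}
\end{prop}

\begin{proof}
Let $G=\SO(2)$. The spaces $\Map(*,\QOp)$ and $\Map(G,\QOp)$ are contractible. This gives the first equivalence. It also shows that we can compute $\Map(\DOp^{fr},\QOp)$ in the category of operads under $G$, with the trivial morphism $G\to\QOp$.

The semidirect product $\POp\mapsto\POp\rtimes G$ is left adjoint to the functor which equips an operad under $G$ with the conjugation action. The right adjoint preserves fibrations, both functors preserve weak equivalences, and $\DOp^{fr}=\DOp\rtimes G$. Hence $\Map(\DOp^{fr},\QOp)$ is the derived space of equivariant morphisms from $\DOp$ to $\QOp$, where $G$ acts trivially on $\QOp$.
\end{proof}

\section{The Hopf cooperad model of the operad of stable curves}\label{sec:model}

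We now enlarge $\BOp$ by adjoining one generator for each edge that can occur in a tree, including the root and the leaves.

\subsubsection{The definition of the model}\label{model:definition}
We call a family of subsets \emph{laminar} if any two of its members are nested or disjoint. Let $\KOp(I)$ be the graded commutative algebra generated by the classes $\omega_{ij}$ and by classes $x_S$ of degree $2$, for $\varnothing\neq S\subset I$, subject to (R1) and to the relations
\begin{gather}
x_Sx_T=0\quad\text{if $\{S,T\}$ is not laminar},\tag{R2}\\
x_S(\omega_{ik}-\omega_{jk})=0\quad\text{if $i,j\in S$ and $k\notin S$}.\tag{R3}
\end{gather}
We define the differential, and the action of a pointed map $f:I_+\to I'_+$ on the new generators, by
\begin{equation*}
d\omega_{ij}=\sum_{S\ni i,j}x_S,\qquad dx_S=0,\qquad f_*x_S=\sum_{T\subset I',\ f^{-1}(T)=S}x_T.
\end{equation*}
The coproducts are defined on all generators by formula~\eqref{eq:coproduct}. We give weight $1$ to every generator. We denote by $\JOp$ the ideal generated by the $x_S$, so that $\KOp/\JOp=\BOp$.

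In arity one, we get the acyclic algebra $\KOp(1)=\Lambda(\omega)\otimes\QQ[x]$, with $d\omega=x$.

\begin{prop}\label{prop:cooperad}
These formulas make $\KOp$ a functor from $\Gamma$ to weight graded commutative dg-algebras, and a Hopf cooperad. The projection $\KOp\to\BOp$ preserves both structures.
\end{prop}

\begin{proof}
We can write $d=\sum_Sx_S\iota_S$, where $\iota_S$ is the derivation of the free algebra that takes $\omega_{ij}$ to $1$ if $i,j\in S$, and vanishes on the other generators. Let $i,j,k$ be distinct. The derivation $\iota_S$ kills the left-hand side of (R1), unless $S$ contains exactly two of the indices. If these are $i$ and $j$, then we get $\omega_{jk}-\omega_{ki}$, which is annihilated by $x_S$. In (R3), a set $T$ which contains $k$ and is laminar with $S$ either contains $S$ or is disjoint from $S$. It therefore contributes equally to $x_Sd\omega_{ik}$ and to $x_Sd\omega_{jk}$. Thus $d$ is well defined.

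The maps $f_*$ are functorial and commute with $d$. They preserve (R1) and (R3) by inspection, and they preserve (R2) because the inverse image of a laminar family is laminar.

By this functoriality, formula~\eqref{eq:coproduct} defines a counital and coassociative structure on the free algebras. The image of a relation $\varrho$ is the sum of $p_*\varrho\otimes1+1\otimes s_*\varrho$ and of mixed terms, which we have to check vanish.
\begin{itemize}
\item For (R1), there is no mixed term if at most one index lies in $P$. If exactly $i$ and $j$ do, the mixed term is $\pm p_*(\omega_{jk}-\omega_{ki})\otimes\omega_{ij}=0$. If all three do, the three classes $p_*\omega$ are equal, and the mixed terms cancel.
\item For (R2), we have $p_*x_S\neq0$ only if $S$ contains $P$ or is disjoint from $P$, and $s_*x_T\neq0$ only if $T\subset P$. Such a pair is laminar.
\item For (R3), if $s_*x_S\neq0$, then $p(i)=p(j)$, so that $p_*(\omega_{ik}-\omega_{jk})=0$. If $s_*(\omega_{ik}-\omega_{jk})\neq0$, then $P$ contains $k$ and meets $S$, so that $p_*x_S=0$.
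\end{itemize}
Finally, the coproducts preserve the weight, and the augmentation ideal of $\KOp(1)$ has positive weight. The number of unary vertices in a non-zero reduced tree-wise coproduct of an element is therefore bounded by its weight. This proves conilpotence.
\end{proof}

\subsubsection{The expansion over trees}\label{model:trees}
For a laminar family $\cS$ of non-empty subsets of $I$, we set $x_{\cS}=\prod_{S\in\cS}x_S$. We denote by $B_{\cS}$ the quotient of $\BOp(I)$ by the elements $\omega_{ik}-\omega_{jk}$ with $i,j\in S$, $k\notin S$ and $S\in\cS$. Our relations are homogeneous in each variable $x_S$, so that
\begin{equation}\tag{$**$}\label{eq:expansion}
\KOp(I)=\bigoplus_{\cS}x_{\cS}\,\QQ[x_S,S\in\cS]\otimes B_{\cS}.
\end{equation}
A laminar family is a tree whose inner edges, and some of whose outer edges, are marked. Each marked edge carries the augmentation ideal of $\QQ[x]$. This is the shape of the model of the operadic James construction in~\cite[\S 2]{FresseExtended}.

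\begin{prop}\label{prop:cohomology}
The cohomology of the component of weight $w$ of $\KOp(I)$ is concentrated in degree $2w$, and has the same dimension as $H^{2w}(\MOp(I))$.
\end{prop}

\begin{proof}
We may assume $|I|\geq2$. We call a subset $S$ inner if $2\leq|S|<|I|$, and we filter~\eqref{eq:expansion} by the number of inner sets that occur in a monomial.

Let $\cS$ be a laminar family of inner sets, and let $\cS^+$ be obtained by adjoining $I$ and the singletons to $\cS$. For $S\in\cS\cup\{I\}$, let $\In(S)$ be the set of maximal members of $\cS^+$ strictly contained in $S$. The open stratum of $\MOp(I)$ indexed by $\cS$ is $\mathcal{M}_{\cS}=\prod_S\mathcal{M}_{0,|\In(S)|+1}$. In $B_{\cS}$, a class $\omega_{ij}$ with $i\neq j$ only depends on the smallest $S$ that contains $i$ and $j$, and on the two members of $\In(S)$ that contain these indices. An Arnold relation either becomes trivial or becomes an Arnold relation between three members of some $\In(S)$. Hence
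\begin{equation*}
B_{\cS}=\bigotimes_{i\in I}\Lambda(\omega_{ii})\otimes\bigotimes_{S\in\cS\cup\{I\}}\AOp(\In(S)),
\end{equation*}
with one factor for each member of $\cS^+$.

For $S\in\cS^+$, let $\partial_S$ be the derivation that takes the generators of the corresponding factor to $1$ and the other generators to $0$. Pick a generator $\theta_S$ in this factor. Then $B_{\cS}=Z_{\cS}\otimes\Lambda(\theta_S,S\in\cS^+)$, where $Z_{\cS}$ is the joint kernel of the $\partial_S$. This kernel is generated by the differences of two generators of the same factor. It is the algebra of logarithmic forms $H^*(\mathcal{M}_{\cS})$.

The summand of the associated graded complex indexed by $\cS$ is $x_{\cS}\QQ[x_S,S\in\cS^+]\otimes B_{\cS}$, with the differential
\begin{equation*}
\sum_{S\in\cS^+}x_S\iota_S=\sum_{T\in\cS^+}\Bigl(\sum_{S\in\cS^+,\ S\supset T}x_S\Bigr)\partial_T.
\end{equation*}
The linear forms in parentheses are related to the $x_S$ by a unitriangular matrix. We therefore have a Koszul complex, whose cohomology is $x_{\cS}Z_{\cS}$.

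The next differential takes $x_{\cS}\alpha$ to $\sum_Sx_{\cS}x_S\iota_S\alpha$, where $S$ runs over the inner sets that can be added to $\cS$. Represent $\omega_{ij}$ by $d\log(z_i-z_j)$. Near the divisor where the points indexed by $S$ collide, we have $z_i-z_j=\epsilon(z'_i-z'_j)$ for $i,j\in S$, where $\epsilon$ is a local equation of the divisor. Hence $\iota_S\alpha$ is the Poincar\'e residue of $\alpha$. In weight $w$, the first page of our spectral sequence is thus the residue complex
\begin{equation*}
H^w(\mathcal{M}_{\varnothing})\to\bigoplus_{|\cS|=1}H^{w-1}(\mathcal{M}_{\cS})\to\cdots\to\bigoplus_{|\cS|=w}H^0(\mathcal{M}_{\cS}).
\end{equation*}
By~\cite[\S 3]{Getzler}, the cohomology of this complex is concentrated in the last term, where it is equal to $H^{2w}(\MOp(I))$. The proposition follows.
\end{proof}

We fix an associator, and hence a pair of models as in \S\ref{background:discs}(1). The space $\langle\KOp\rangle(1)$ is contractible. By Proposition~\ref{prop:fixed points}, there is a morphism $\phi$ that fits in a homotopy commutative diagram of operads:
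\begin{equation*}
\xymatrix{\DOp\ar[r]\ar[d]&\DOp^{fr}\ar[r]\ar[d]&\MOp\ar@{.>}[d]^{\phi}\\
\langle\AOp\rangle\ar[r]&\langle\BOp\rangle\ar[r]&\langle\KOp\rangle.}
\end{equation*}

\begin{thm}\label{thm:model}
The morphism $\phi$ is a model. The morphism $\RO(\MOp)\to\RO(\DOp)$ induced by $q$ is therefore equivalent to the projection $\KOp\to\AOp$.
\end{thm}

\begin{proof}
The adjoint of $\phi$ induces an algebra morphism $H^*(\KOp(I))\to H^*(\MOp(I))$. By Keel's theorem and Proposition~\ref{prop:cohomology}, it is enough to prove that this morphism is onto in degree $2$. Let $r=|I|\geq2$.

The right-hand square of the diagram induces a map of relative cohomology groups
\begin{equation*}
\phi_I:H^2(\JOp(I))\to H^2(\MOp(I),\DOp^{fr}(I)).
\end{equation*}
The source has the $2^r-1$ classes $x_S$ as a basis. The analogous map $\phi_1$ in arity one is bijective, because the connecting morphisms identify it with $H^1(\BOp(1))\to H^1(\SO(2))$.

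For each non-empty subset $S\subset I$, choose points $a\in\DOp^{fr}(I/S)$ and $b\in\DOp^{fr}(S)$. The operation $\theta\mapsto a\circ\theta\circ b$ is a map from the arrow $\DOp^{fr}(1)\to\MOp(1)$ to the arrow $\DOp^{fr}(I)\to\MOp(I)$. The spaces of $\langle\BOp\rangle$ are connected, so that the images of $a$ and $b$ can be joined to the points given by the augmentations. On our models, this operation is thus represented by the map $\KOp(I)\to\KOp(1)$ induced by the characteristic function $I_+\to\{1\}_+$ of $S$. This map takes $x_S$ to $x$, and the other classes $x_T$ to zero. Since these operations commute with $\phi_I$ and $\phi_1$, the map $\phi_I$ is injective.

Now consider the exact sequence
\begin{equation*}
H^1(\DOp^{fr}(I))\to H^2(\MOp(I),\DOp^{fr}(I))\to H^2(\MOp(I)).
\end{equation*}
The dimensions of the outer terms are $r(r+1)/2$ and $2^r-1-r(r+1)/2$, and we have just seen that the middle term has dimension at least $2^r-1$. Hence $\phi_I$ is bijective and the second map of the sequence is onto. It follows that $H^2(\KOp(I))\to H^2(\MOp(I))$ is onto.
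\end{proof}

\section{The vanishing of the higher Hochschild homology}\label{sec:vanishing}

We now use $\KOp$, $\BOp$ and $\AOp$ as functors on $\Gamma$. A subscript $w$ refers to the component of weight $w$.

\subsubsection{The Hochschild complex of the sphere}\label{vanishing:complex}
Let $S^1=\Delta^1/\partial\Delta^1$ and $S^2=S^1\wedge S^1$, regarded as simplicial objects of $\Gamma$. Let $F$ be a functor from $\Gamma$ to finite dimensional cochain complexes, whose degrees lie in a fixed finite range. Following~\cite{Pirashvili}, we form the total complex $\CH(F)$ of the simplicial complex $F(S^2_{\bullet})$. An element of internal degree $m$ and of simplicial degree $n$ has degree $m-n$ in $\CH(F)$.

The functor $\CH$ is exact and preserves objectwise quasi-isomorphisms. The shuffle map $\CH(F)\otimes\CH(G)\to\CH(F\otimes G)$ is a quasi-isomorphism, and it commutes with the symmetry isomorphisms. We say that a morphism is a \emph{spherical equivalence} if $\CH$ takes it to a quasi-isomorphism. This class is stable under tensor products and retracts.

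The next statement is the central step of the paper.

\begin{thm}\label{thm:vanishing}
The complex $\CH(\JOp_w)$ is acyclic for every $w$. Equivalently, the projection $\KOp_w\to\BOp_w$ is a spherical equivalence.
\end{thm}

\begin{proof}
The maps $f_*$ preserve the polynomial degree in the variables $x_S$, and the differential raises this degree by one. It is therefore enough to prove that $\CH(F)$ is acyclic when $F$ is the part of $\KOp_w$ of a given polynomial degree $e\geq1$, with zero differential.

By~\eqref{eq:expansion}, we have a decomposition
\begin{equation*}
F(I)=\bigoplus_{\varnothing\neq U\subset I}F(I)_U,
\end{equation*}
where $F(I)_U$ collects the summands for which $U$ is the union of the members of $\cS$. Inverse images commute with unions. Hence a pointed map $f:I_+\to I'_+$ sends $F(I)_U$ into the sum of the $F(I')_{U'}$ such that $f^{-1}(U')=U$.

Let $E(I)$ be the algebra of $\QQ$-valued functions on the set of subsets of $I$. It is a functor on $\Gamma$, with $(f_*u)(U')=u(f^{-1}(U'))$. We let $u\in E(I)$ act on $F(I)_U$ by the scalar $u(U)$. The above observation gives $f_*(uz)=f_*(u)f_*(z)$, so that $F$ is a module over $E$.

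Let $\bar E\subset E$ be the ideal of the functions that vanish on the empty set. The module $\bar E(I)$ is a direct summand of $E(I)$. We have $\bar E(I)\otimes_{E(I)}F(I)=F(I)$, because the empty set does not occur in the decomposition of $F(I)$. The two-sided bar construction
\begin{equation*}
\cdots\to\bar E\otimes E\otimes E\otimes F\to\bar E\otimes E\otimes F\to\bar E\otimes F\to F\to0
\end{equation*}
is consequently an exact sequence of functors on $\Gamma$. By the K\"unneth formula, and the spectral sequence of a first quadrant bicomplex, we are reduced to proving that $\CH(\bar E)$ is acyclic.

We have $E(I)=R^{\otimes I}$, where $R=\QQ\times\QQ$. The map $f_*$ multiplies the factors that have the same image, and applies an augmentation $R\to\QQ$ to the factors sent to the base point. Thus $E(S^1_{\bullet})$ is the bar construction of $R$, whose homology is $\mathrm{Tor}^R(\QQ,\QQ)=\QQ$. The bisimplicial module $E(S^1_m\wedge S^1_{\bullet})=E(S^1_{\bullet})^{\otimes m}$ then has homology $\QQ$ for each $m$, so that its diagonal $E(S^2_{\bullet})$ has homology $\QQ$. Since $E=\QQ\oplus\bar E$, the proof is complete.
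\end{proof}

\subsubsection{The Lie models}\label{vanishing:Lie}
We call \emph{weighted algebra} a weight graded commutative dg-algebra $A$ with $A_0=\QQ$, and whose components $A_w$, $w\geq1$, are finite dimensional and concentrated in positive degrees. Let $\bar A=\bigoplus_{w\geq1}A_w$. Let $L(A)=\bigoplus_{w\geq1}L_w(A)$ be Quillen's construction on the graded dual of $A$. This is the free Lie algebra on the desuspended dual of $\bar A$, with a differential determined by the differential and the product of $A$.

We recall its standard properties, which follow from the bar duality between commutative and Lie algebras. The complexes $L_w(A)$ are finite dimensional and non-negatively graded. The functor $L$ preserves weight graded quasi-isomorphisms, and $L(A\otimes A')\to L(A)\times L(A')$ is a quasi-isomorphism. The weight graded Chevalley--Eilenberg algebra of $L(A)$ is a natural Sullivan resolution of $A$.

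\begin{prop}\label{prop:Lie comparison}
For $w\geq2$, the morphism $L_w(\KOp)^{\vee}\to L_w(\AOp)^{\vee}$ is a spherical equivalence.
\end{prop}

\begin{proof}
The bracket length defines a finite filtration of $L_w(A)^{\vee}$. Up to a shift, its subquotients are natural direct summands of the weight $w$ components of the tensor powers $\bar A^{\otimes k}$, for $k\leq w$. Theorem~\ref{thm:vanishing} therefore implies that $L_w(\KOp)^{\vee}\to L_w(\BOp)^{\vee}$ is a spherical equivalence for all $w$.

We have $\BOp(I)=\AOp(I)\otimes\Lambda(\omega)^{\otimes I}$, and $L(\Lambda(\omega))$ is the one dimensional Lie algebra in weight $1$. Hence $L_w(\BOp)^{\vee}\to L_w(\AOp)^{\vee}$ is an objectwise quasi-isomorphism for $w\geq2$.
\end{proof}

We treat weight one by a direct computation.

\begin{prop}\label{prop:weight one}
Let $F$ be the kernel of the surjection $\KOp_1\to\AOp_1$. The cohomology of $\CH(\KOp_1)$ is $\QQ$, in degree $-3$. The cohomology of $\CH(F)$ is $\QQ$, in degree $-1$.
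\end{prop}

\begin{proof}
Let $V(I)=\QQ[I_+]/\QQ*$. The homology of $V(S^2_{\bullet})$ is $\QQ$, in simplicial degree $2$. By the K\"unneth formula, the homology of $\mathrm{Sym}^2(V)(S^2_{\bullet})$ is $\QQ$, in simplicial degree $4$. Now $\KOp_1/\JOp_1=\BOp_1$ is the functor $\mathrm{Sym}^2(V)$ placed in degree $1$. The functor $F/\JOp_1$ is spanned by the classes $\omega_{ii}$, and is therefore $V$ placed in degree $1$. We conclude by Theorem~\ref{thm:vanishing}.
\end{proof}

\section{The comparison of mapping spaces}\label{sec:mapping}

We study the morphisms with source $\DOp$ by means of a tower whose layers are operads of Eilenberg--MacLane spaces. We examine these layers first.

\subsubsection{The Eilenberg--MacLane operads}\label{mapping:abelian}
Let $N$ be a contravariant functor from $\Gamma$ to chain complexes, with $N(\varnothing)=0$. The formula $a\circ_Pb=p^*a+s^*b$ makes $N$ an operad in chain complexes, for the monoidal structure given by the direct sum. We apply the Dold--Kan functor to the connective covers, and we get an operad in simplicial sets $\EM(N)$, with $\pi_k\EM(N)(I)=H_k(N(I))$. This operad has one operation of arity zero, and the zero elements define a morphism from the commutative operad to $\EM(N)$. The functor $\EM$ preserves homotopy fiber sequences. We write $\Sigma N$ for the suspension of $N$.

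The following statement is a combination of known results.

\begin{prop}\label{prop:abelian mapping spaces}
Let $F$ be a functor as in \S\ref{vanishing:complex}, such that $F(\varnothing)=0$ and $F(1)$ is acyclic. For all $k\geq0$, we have
\begin{equation*}
\pi_k\Map(\DOp,\EM(F^{\vee}))\simeq H^{k-3}(\CH(F))^{\vee}.
\end{equation*}
\end{prop}

\begin{proof}
Let $N=F^{\vee}$ and $\QOp=\EM(\Sigma^3N)$, so that $\QOp(0)\sim\QOp(1)\sim*$. By \S\ref{background:discs}(2), we have $\Map(\DOp,\EM(N))\sim\Omega^3\Map(\DOp_+,\QOp)$.

The delooping theorem of~\cite{Ducoulombier,DucoulombierTurchin} (see also~\cite{BoavidaWeiss}) applies to any morphism $\DOp_+\to\QOp$ with $\QOp(0)\sim\QOp(1)\sim*$. It identifies $\Omega^3\Map(\DOp_+,\QOp)$ with the derived space of morphisms of infinitesimal $\DOp_+$-bimodules from $\DOp_+$ to $\QOp$.

In our case, the bimodule structure of $\QOp$ comes from the action of $\Gamma$. By~\cite[\S 6]{AroneTurchin}, this space of bimodule morphisms is then the derived space of natural transformations, over $\Gamma$, from the functor $I\mapsto(S^2)^I$ to $\QOp$. The source is the geometric realization of the functors represented by the pointed sets $S^2_n$. By the Yoneda lemma, we obtain the space $\Tot\QOp(S^2_{\bullet})$, whose homotopy groups are the homology groups of $\Sigma^3\CH(F)^{\vee}$.
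\end{proof}

\subsubsection{The weight tower}\label{mapping:tower}
Let $\MC_{\bullet}$ be the Maurer--Cartan space of a nilpotent dg Lie algebra~\cite{Hinich,GetzlerLie}. This functor preserves products, takes surjections to fibrations, and takes an abelian dg Lie algebra $L$ to the Eilenberg--MacLane space of $\Sigma L$. For a weighted algebra $A$, with $L=L(A)$, we set
\begin{equation*}
\langle A\rangle_w=\MC_{\bullet}(L/L_{>w}).
\end{equation*}
These spaces form a tower of fibrations. Its limit is the realization of the Chevalley--Eilenberg algebra of $L$, and hence represents the derived realization $\langle A\rangle$.

The ideal $L_w$ is central in $L/L_{>w}$. The mapping cone $L'=L/L_{>w}\oplus\Sigma L_w$ of its inclusion is therefore a dg Lie algebra, in which $\Sigma L_w$ is central. The projection $L'\to L/L_{>w-1}$ is a surjection with an acyclic central kernel, and the projection $L'\to\Sigma L_w$ is a surjection with kernel $L/L_{>w}$. We obtain a natural homotopy fiber sequence
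\begin{equation*}
\langle A\rangle_w\to\langle A\rangle_{w-1}\to\EM(\Sigma^2L_w(A)).
\end{equation*}
All three functors preserve quasi-isomorphisms, and take tensor products to products up to weak equivalence. We can thus apply them to $\COp=\KOp$ and to $\COp=\AOp$, and we get homotopy fiber sequences of operads.

We still have to identify the operad structure of the base. The inverse of the equivalence $L_w(A\otimes A')\to L_w(A)\oplus L_w(A')$ is represented by the sum of the two maps induced by the augmentations. These sums define a lax symmetric monoidal structure on $L_w$. If we compose a coproduct~\eqref{eq:coproduct} with the augmentation of one factor, we get $p_*$ or $s_*$. Hence the base is the operad that \S\ref{mapping:abelian} associates to the functor $\Sigma^2L_w(\COp)$ on $\Gamma$. In the same way, $\langle\COp\rangle_1=\EM(\COp_1^{\vee})$.

We can now compare our two operads.

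\begin{thm}\label{thm:comparison}
There is a weak equivalence
\begin{equation*}
\Map(\DOp,\DOp^{\QQ})\sim\Map(\DOp,\MOp^{\QQ})\times K(\QQ,1),
\end{equation*}
whose first component is given by composition with $q^{\QQ}:\DOp^{\QQ}\to\MOp^{\QQ}$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:model}, we may replace $q^{\QQ}$ by $\langle\AOp\rangle\to\langle\KOp\rangle$. We write $X_w=\Map(\DOp,\langle\AOp\rangle_w)$ and $Y_w=\Map(\DOp,\langle\KOp\rangle_w)$.

Let $w\geq2$, and let $N$ be the mapping cone of $\Sigma^2L_w(\AOp)\to\Sigma^2L_w(\KOp)$. We have $N(\varnothing)=0$. The complex $N(1)$ is acyclic, because $\KOp(1)$ and $\AOp(1)$ are quasi-isomorphic to $\QQ$. Propositions~\ref{prop:Lie comparison} and~\ref{prop:abelian mapping spaces} imply that $\Map(\DOp,\EM(N))$ is contractible. The map
\begin{equation*}
\Map(\DOp,\EM(\Sigma^2L_w(\AOp)))\to\Map(\DOp,\EM(\Sigma^2L_w(\KOp)))
\end{equation*}
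is therefore a weak equivalence. By the fiber sequences of \S\ref{mapping:tower}, the left-hand square below is homotopy cartesian:
\begin{equation*}
\xymatrix{X_w\ar[r]\ar[d]&Y_w\ar[d]\\X_{w-1}\ar[r]&Y_{w-1},}
\qquad\qquad
\xymatrix{\Map(\DOp,\langle\AOp\rangle)\ar[r]\ar[d]&\Map(\DOp,\langle\KOp\rangle)\ar[d]\\X_1\ar[r]&Y_1.}
\end{equation*}
We compose these squares and we pass to the homotopy limit over $w$. It follows that the right-hand square is homotopy cartesian as well.

Let $F$ be the kernel of $\KOp_1\to\AOp_1$. We have a homotopy fiber sequence $X_1\to Y_1\to\Map(\DOp,\EM(F^{\vee}))$. By Propositions~\ref{prop:weight one} and~\ref{prop:abelian mapping spaces}, the components of $Y_1$ are contractible, and the base of this sequence is a $K(\QQ,2)$. Hence $X_1$ is equivalent to $Y_1\times K(\QQ,1)$ over $Y_1$. The theorem follows by pullback.
\end{proof}

\section{The applications to homotopy automorphisms and to associators}\label{sec:applications}

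We now have everything that is needed to prove the result announced in the introduction.

\begin{thm}\label{thm:main}
The components of the space $\Aut^h(\MOp^{\QQ})$ of homotopy automorphisms of the operad $\MOp^{\QQ}$ are contractible. There is an isomorphism of groups
\begin{equation*}
\rho:\GT(\QQ)\xrightarrow{\simeq}\pi_0\Aut^h(\MOp^{\QQ})
\end{equation*}
such that $\rho(g)\circ q^{\QQ}$ is homotopic to $q^{\QQ}\circ g$, for every $g\in\GT(\QQ)$.
\end{thm}

\begin{proof}
Let $\mathsf{d}=\RO(\DOp)$ and $\mathsf{m}=\RO(\MOp)$, and let $\kappa:\mathsf{m}\to\mathsf{d}$ be induced by $q$. The spaces $\MOp(r)$ are simply connected and of finite type, so that $\mathsf{m}\to\RO\langle\mathsf{m}\rangle$ is a quasi-isomorphism. The realization therefore identifies $\Map(\mathsf{m},\mathsf{m})$ with $\Map(\MOp^{\QQ},\MOp^{\QQ})$, and reverses compositions. We can thus work with Hopf cooperads, and we write $[-,-]$ for homotopy classes.

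By adjunction, Theorem~\ref{thm:comparison} gives an equivalence $\Map(\mathsf{d},\mathsf{d})\sim\Map(\mathsf{m},\mathsf{d})\times K(\QQ,1)$. In particular, the map
\begin{equation}\tag{$\dagger$}\label{eq:bijection}
[\mathsf{d},\mathsf{d}]\to[\mathsf{m},\mathsf{d}],\qquad g\mapsto g\kappa,
\end{equation}
is a bijection. Suppose that $g$ is invertible, and let $Z$ be the component of $g\kappa$ in $\Map(\mathsf{m},\mathsf{d})$. By \S\ref{background:discs}(3), the product $Z\times K(\QQ,1)$ is a $K(\QQ,1)$. The group $\QQ$ is not a product of two non-trivial groups, so that $Z$ is contractible.

Proposition~\ref{prop:fixed points} gives $\Map(\mathsf{m},\mathsf{m})\sim\Map(\mathsf{m},\mathsf{d})^{h\SO(2)}$, where the map that forgets the fixed point structure is the composition with $\kappa$. The connected group $\SO(2)$ preserves $Z$, and $Z^{h\SO(2)}$ is contractible. There is therefore a unique class $\rho(g)\in[\mathsf{m},\mathsf{m}]$ such that
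\begin{equation*}
\kappa\rho(g)=g\kappa,
\end{equation*}
and its component is contractible. The uniqueness implies that $\rho$ preserves the identity and compositions. Thus $\rho$ is a morphism from the group of invertible classes of $[\mathsf{d},\mathsf{d}]$ to the group of invertible classes of $[\mathsf{m},\mathsf{m}]$. It is injective because~\eqref{eq:bijection} is injective.

Finally, let $f\in[\mathsf{m},\mathsf{m}]$ be invertible. Since~\eqref{eq:bijection} is surjective, there are classes $g,g'\in[\mathsf{d},\mathsf{d}]$ such that $\kappa f=g\kappa$ and $\kappa f^{-1}=g'\kappa$. Then $gg'\kappa=\kappa=g'g\kappa$. By the injectivity of~\eqref{eq:bijection}, the class $g$ is invertible, and hence $f=\rho(g)$. We conclude by \S\ref{background:discs}(3).
\end{proof}

We end with the application to formality. By a formality quasi-isomorphism of $\MOp$, we mean an isomorphism $H^*(\MOp)\to\RO(\MOp)$ in the homotopy category of Hopf cooperads. We do not require it to induce the identity on cohomology. Correspondingly, we allow our associators to have any non-zero parameter.

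\begin{thm}\label{thm:associators}
The formality quasi-isomorphisms of the operad $\MOp$ are in $\GT(\QQ)$-equivariant bijection with the rational Drinfeld associators.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:cohomology}, the cohomology of $\KOp$ is concentrated in polynomial degree zero with respect to the variables $\omega_{ij}$. The quotient of $\KOp$ by the ideal generated by the $\omega_{ij}$ and the $d\omega_{ij}$ is thus $H^*(\KOp)$, and the projection is a quasi-isomorphism of Hopf cooperads. By Theorem~\ref{thm:model}, we have $H^*(\KOp)\simeq H^*(\MOp)$. We are left with classifying the isomorphisms $\KOp\to\mathsf{m}$ in the homotopy category.

The associators form a torsor under $\GT(\QQ)$~\cite{Drinfeld}. So do the isomorphisms $\mu:\AOp\to\mathsf{d}$, by \S\ref{background:discs}(3). The construction of \S\ref{background:discs}(1) is equivariant, and hence identifies these two sets. Let $\mu_0$ correspond to the associator chosen in \S\ref{sec:model}, and let $\phi_0:\KOp\to\mathsf{m}$ be the isomorphism of Theorem~\ref{thm:model}. For $\mu=g\mu_0$, the class $\rho(g)\phi_0$ is the unique morphism $\KOp\to\mathsf{m}$ whose composite with $\kappa$ is $\KOp\to\AOp\xrightarrow{\mu}\mathsf{d}$. By Theorem~\ref{thm:main}, the map $g\mu_0\mapsto\rho(g)\phi_0$ is the required bijection.
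\end{proof}

\end{document}
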